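# Bernstein–von Mises theorems for non-Abelian X-ray transforms on simple manifolds with Gaussian process priors of any regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bayesian inference on linear functionals is studied in non-linear inverse regression models with rescaled Gaussian process priors. For the non-Abelian X-ray transform, a Bernstein–von Mises theorem is proved on every simple surface, and on simple manifolds of any dimension $d$ whenever the true field is identifiable. It holds for smooth true fields with no support condition and for the whole range $\alpha>d/2$ of prior regularities, in total variation and with a polynomial rate. The main analytical result is that the Fisher information operator is an isomorphism of $C^\infty(M)$. This confirms a prediction of Monard, Nickl and Paternain and the corresponding case of a conjecture of Mazzeo and Monard. The statistical argument also lowers the regularity needed in the inverse problem for the Schrödinger equation.

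## 1. Introduction

This paper concerns inference on an unknown function $\theta$ from observations
$$Y_i=\mathscr G(\theta)(X_i)+\varepsilon_i,\qquad i=1,\dots,N,\tag{1}$$
where $\mathscr G$ is a non-linear map defined by a differential equation, the $X_i$ are random design points and the $\varepsilon_i$ are Gaussian errors. A Bernstein–von Mises (BvM) theorem says that the posterior law of a functional $\langle\theta,\psi\rangle$ is asymptotically normal with the efficient variance. It implies that credible intervals are also confidence intervals.

Monard, Nickl and Paternain [MNP21b] proved such theorems for a Schrödinger equation and for the non-Abelian X-ray transform. Their X-ray theorem has three restrictions: the manifold is the Euclidean disk, the true field vanishes near the boundary, and the prior has integer regularity $\alpha>8$.

The first two restrictions come from the inversion of the Fisher information operator, which rests on the explicit spectral theory in [M20]. Remark 2.3 of [MNP21b] suggests that this inversion should be possible on all simple manifolds. For the unattenuated transform, Mazzeo and Monard [MM] formulated this as part of a conjecture on weighted normal operators. The cases previously known are constant curvature disks [M20, MMZ] and a different weight for which the transmission calculus applies [MNP19]. See [M23] for a survey and [BN] for related stability estimates on the disk.

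The third restriction comes from the requirement $N\bar\delta_N^3\to0$ on the uniform contraction rate $\bar\delta_N$ of the posterior. Cubic conditions of this kind also appear in the later treatments [N23, R24].

We remove all three restrictions. Theorem 6.1 shows that on any simple manifold, the information operator of an injective X-ray transform with an invertible matrix weight is an isomorphism of $C^\infty(M)$. Theorem 2.1 then gives the BvM theorem for all $\alpha>d/2$, which is the whole range in which the prior is a random function. For the Schrödinger equation in dimension two, Theorem 2.2 lowers the requirement $\alpha>10$ to $\alpha>(3+\sqrt{17})/2\approx3.56$.

The inversion uses no model geometry. We prove a compactness estimate, deduce conormal regularity by the method of Kohn and Nirenberg [KN], and obtain regularity in the normal direction from Abel integral equations. The full range of $\alpha$ requires two more facts: the non-linearity is controlled by the $H^{-1/2}$ norm, in which the problem is Lipschitz stable, and a Hölder field with the scattering data of a smooth field is itself smooth. The statistical argument is an infinitesimal version of the change of variables in [CR, MNP21b], combined with Stein's lemma. Stein's method was brought to semi-parametric BvM theorems by Rosa [R26], with applications to white noise and histogram models.

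Section 2 states the results for the two models and Section 3 a general BvM theorem. Their proofs are in Sections 4 and 5, and Section 6 contains the analysis of X-ray transforms. Throughout, $C^\infty$ means smooth up to the boundary, $H^\alpha$ and $C^\beta$ are the Sobolev and Hölder spaces, and matrices carry the Frobenius inner product.

## 2. Main results for PDE models

### 2.1. Observation setting, prior and posterior

Let $\mathcal Z$ be the closure of a bounded smooth domain in $\mathbb R^d$, with a smooth positive density and $L^2$ inner product $\langle\cdot,\cdot\rangle$. The parameter space $\Theta$ consists of the continuous functions from $\mathcal Z$ to a fixed Euclidean space. In (1), the $X_i$ have law $\lambda$ on a space $\mathcal X$, the $\varepsilon_i$ are standard Gaussian vectors, and all these variables are independent. We write $D_N$ for the data and $P_\theta^N$ for their law. The symbol $O_P$ refers to $P_{\theta_0}^N$, where $\theta_0$ is the true parameter.

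Fix a real number $\alpha>d/2$. Let $\theta'$ be a centred Gaussian random element of $\Theta$ whose reproducing kernel Hilbert space (RKHS) is $H^\alpha(\mathcal Z)$, up to equivalence of norms. Independent Whittle–Matérn components give an example. As in [MNP21b], the prior $\Pi_N$ is the law of
$$\theta'/(\sqrt N\delta_N),\qquad \delta_N=N^{-\alpha/(2\alpha+d)}.$$
The posterior is $d\Pi(\theta|D_N)\propto e^{\ell_N(\theta)}d\Pi_N(\theta)$, where $\ell_N(\theta)=-\frac12\sum_i|Y_i-\mathscr G(\theta)(X_i)|^2$. Its mean is denoted by $\bar\theta_N$.

Let $\mathbb I_\theta$ be the derivative of $\mathscr G$ at $\theta$. Given $\psi\neq0$, the *information equation* $\mathbb I_{\theta_0}^*\mathbb I_{\theta_0}\tilde\psi=\psi$ means that
$$\langle\mathbb I_{\theta_0}\tilde\psi,\mathbb I_{\theta_0}h\rangle_{L^2_\lambda}=\langle\psi,h\rangle\qquad\text{for all }h\in\Theta.\tag{2}$$
For a solution $\tilde\psi$, put
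$$v_\psi=\|\mathbb I_{\theta_0}\tilde\psi\|_{L^2_\lambda}^2>0,\qquad \mathbb W_N=\frac1{\sqrt N}\sum_{i=1}^N\big\langle Y_i-\mathscr G(\theta_0)(X_i),\mathbb I_{\theta_0}\tilde\psi(X_i)\big\rangle .$$
Then $\mathbb W_N\to^dN(0,v_\psi)$ under $P_{\theta_0}^N$. We say that *the BvM theorem holds for $\psi$ at rate $r_N$* if
$$\begin{aligned}&\big\|\mathcal L\big(\sqrt N\langle\theta-\bar\theta_N,\psi\rangle\,\big|\,D_N\big)-N(0,v_\psi)\big\|_{TV}=O_P(r_N),\\&\sqrt N\langle\bar\theta_N-\theta_0,\psi\rangle=\mathbb W_N+O_P(r_N).\end{aligned}\tag{3}$$

### 2.2. Normal approximation for non-Abelian X-ray transforms

Let $M$ be a *simple* Riemannian manifold of dimension $d\ge2$: compact, connected, non-trapping, with strictly convex boundary and no conjugate points. It is diffeomorphic to a closed ball, and we take $\mathcal Z=M$. We refer to [PSU23] for the geometric background.

The maximal unit speed geodesics $\gamma:[0,\tau]\to M$ are parametrised by the influx boundary $\mathcal X=\partial_+SM$. Let $d\gamma=\mu\,d\Sigma^{2d-2}$ be the measure in Santaló's formula, where $\mu$ is the normal component of the initial velocity. Following [MNP21b, Section 6.1], the design law is
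$$d\lambda=c_M\,\tau^{-1}d\gamma,$$
with $c_M$ a normalising constant. On the Euclidean disk this is the uniform law in fan-beam coordinates.

For $\theta\in\Theta=C(M,\mathfrak{so}(n))$, solve $U_\theta'+\theta(\gamma(t))U_\theta=0$ with $U_\theta(\tau)=\mathrm{Id}$. The forward map is the scattering data $\mathscr G(\theta)(\gamma)=C_\theta(\gamma)=U_\theta(0)\in SO(n)$. Variation of constants gives
$$\mathbb I_\theta h(\gamma)=C_\theta(\gamma)\int_0^\tau U_\theta(t)^{-1}h(\gamma(t))U_\theta(t)\,dt.\tag{4}$$

Call a smooth field $\theta_0$ *identifiable* if no other smooth field has the same scattering data and $\mathbb I_{\theta_0}$ is injective on smooth fields. Every smooth field is identifiable if $d=2$ [PSU12]. The same is true if $d\ge3$ and $M$ carries a smooth strictly convex function [PSUZ], as it does in non-positive curvature.

**Theorem 2.1.** *Let $M$ be simple, $\alpha>d/2$ and $\theta_0\in C^\infty(M,\mathfrak{so}(n))$. If $d\ge3$, assume that $\theta_0$ is identifiable. Then for every non-zero $\psi\in C^\infty(M,\mathfrak{so}(n))$, equation (2) has a unique smooth solution, and the BvM theorem holds for $\psi$ at rate*
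$$r_N=\sqrt N\delta_N^2=N^{-\frac{2\alpha-d}{4\alpha+2d}}.$$

The range of $\alpha$ cannot be enlarged, since for $\alpha\le d/2$ no Gaussian measure on $L^2(M)$ has RKHS $H^\alpha$. Identifiability cannot be dropped either. Two fields with equal scattering data generate the same observations, and (2) has no solution for $0\ne\psi\in\ker\mathbb I_{\theta_0}$.

### 2.3. Normal approximation for the Schrödinger equation

Let $\mathcal X=\mathcal Z$, both with normalised Lebesgue measure. Let $u_f$ solve $\frac12\Delta u-fu=0$ with fixed smooth positive boundary values. Put $\mathscr G(\theta)=u_{\phi\circ\theta}$, where $\phi:\mathbb R\to(f_{\min},\infty)$, $f_{\min}\ge0$, is a regular link function. This means that $\phi$ is a smooth bijection with $\phi'>0$ and with bounded derivatives of all positive orders.

**Theorem 2.2.** *Let $\theta_0\in C^\infty(\mathcal X)$, and let $0\neq\psi\in C^\infty(\mathcal X)$ vanish on $\partial\mathcal X$ together with its derivatives of order at most two. If*
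$$\frac{\alpha}{2\alpha+d}\cdot\frac{\alpha}{\alpha+2}>\frac14,$$
*then the BvM theorem holds for $\psi$ at rate $r_N=\sqrt N\delta_N^{2\alpha/(\alpha+2)}\to0$.*

We do not claim that this threshold is sharp. In both theorems, as in [MNP21b], $\theta_0$ and $\psi$ are smooth. We have not proved versions for a general $\theta_0\in H^\alpha$.

### 2.4. Application to uncertainty quantification

In either setting, let $R_N$ be the radius of the level $1-\xi$ credible interval centred at $\langle\bar\theta_N,\psi\rangle$. By the first line of (3), $\sqrt NR_N$ converges in probability to the $(1-\xi)$-quantile of $|N(0,v_\psi)|$. By the second line, the interval contains $\langle\theta_0,\psi\rangle$ with probability tending to $1-\xi$. The variance $v_\psi$ is the semi-parametric information bound [MNP21b, Proposition 3.9].

## 3. BvM in regression models with Gaussian process priors

We assume that $(\theta,x)\mapsto\mathscr G(\theta)(x)$ is measurable, and write
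$$R(h)=\mathscr G(\theta_0+h)-\mathscr G(\theta_0)-\mathbb I_{\theta_0}h.$$

**Condition 3.1.** For all $\theta,h\in\Theta$ and $x\in\mathcal X$, the map $s\mapsto\mathscr G(\theta+sh)(x)$ is $C^1$, and its derivative $\mathbb I_\theta h(x)$ at $s=0$ is linear in $h$. For a fixed $C$, we have $\|\mathscr G(\theta)\|_\infty\le C$ and $\|\mathbb I_\theta h\|_\infty\le C\|h\|_\infty$.

For $m>0$ define
$$\begin{aligned}\mathcal B_N(m)&=\{\theta_1+\theta_2:\ \|\theta_1\|_{H^\alpha}\le m,\ \|\theta_2\|_\infty\le m\delta_N\},\\ \Theta_N(m)&=\{\theta\in\mathcal B_N(m):\ \|\mathscr G(\theta)-\mathscr G(\theta_0)\|_{L^2_\lambda}\le m\delta_N\}.\end{aligned}$$

**Condition 3.2.** We have $\theta_0\in H^\alpha$, and (2) has a solution $\tilde\psi\in H^\alpha$. There are sequences $a_N\ge\delta_N$ and $b_N\geq0$ such that, for each fixed $m$, all large $N$ and uniformly in $\theta\in\Theta_N(m)$,
$$\|(\mathbb I_\theta-\mathbb I_{\theta_0})\tilde\psi\|_{L^2_\lambda}\lesssim a_N,\qquad|\langle R(\theta-\theta_0),\mathbb I_{\theta_0}\tilde\psi\rangle_{L^2_\lambda}|\lesssim b_N.$$

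**Theorem 3.3.** *Under Conditions 3.1 and 3.2, the BvM theorem holds for $\psi$ at rate $r_N=\sqrt N(\delta_Na_N+b_N)$.*

## 4. Proof of Theorem 3.3

### 4.1. Localisation of the posterior measure

**Lemma 4.1.** *There are $L,m>0$ such that, on an event $\mathcal C_N$ with $P_{\theta_0}^N(\mathcal C_N)\to1$,*
$$\int e^{\ell_N(\theta)-\ell_N(\theta_0)}d\Pi_N(\theta)\ge e^{-LN\delta_N^2},\qquad\Pi(\Theta_N(m)^c|D_N)\le e^{-N\delta_N^2}.$$

*Proof.* For uniformly bounded $\mathscr G$, the general contraction theorem [N23, Theorem 1.3.2, with Proposition 1.3.1 and Lemma 1.3.3] gives these conclusions under three hypotheses. They are stated for the distance $\|\mathscr G(\theta)-\mathscr G(\vartheta)\|_{L^2_\lambda}$:

1. the $\delta_N$-ball about $\theta_0$ has prior mass at least $e^{-AN\delta_N^2}$;
2. $\Pi_N(\mathcal B_N(m)^c)\le e^{-BN\delta_N^2}$, with $B$ large enough in terms of $A$;
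3. the metric entropy of $\mathcal B_N(m)$ at some multiple of $\delta_N$ is at most $N\delta_N^2$.

By Condition 3.1 it suffices to check them for $\|\cdot\|_\infty$. The unit ball of $H^\alpha$ has $\epsilon$-entropy $O(\epsilon^{-d/\alpha})$ in that norm [ET], and $\delta_N^{-d/\alpha}=N\delta_N^2$. This gives the third hypothesis. By [LL, Theorem 1.2], the same entropy bound gives $-\log\Pr(\|\theta'\|_\infty\le\epsilon)\lesssim\epsilon^{-2d/(2\alpha-d)}$. Hence $-\log\Pi_N(\|\theta\|_\infty\le c\delta_N)\lesssim N\delta_N^2$ for each $c>0$. The first hypothesis follows from the Cameron–Martin theorem, and the second, for large $m$, from Borell's inequality [GN, Section 2.6]. ∎

The next lemma lets us avoid uniform bounds on empirical processes.

**Lemma 4.2.** *If $T=T(\theta,D_N)$ satisfies $\int E_\theta^Ne^{|T|}d\Pi_N(\theta)\lesssim e^{cN\delta_N^2}$ for some $c$, then $E^\Pi[\,|T|\mid D_N]=O_P(N\delta_N^2)$.*

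*Proof.* By Lemma 4.1 and Fubini's theorem,
$$E_{\theta_0}^N\big[1_{\mathcal C_N}E^\Pi[e^{|T|}\mid D_N]\big]\le e^{LN\delta_N^2}\int E_\theta^Ne^{|T|}d\Pi_N(\theta).$$
Apply Markov's inequality and then Jensen's inequality. ∎

### 4.2. Expansion of the score

Put $w_\theta=\mathbb I_\theta\tilde\psi$, $w=w_{\theta_0}$, $\Delta_\theta=\mathscr G(\theta)-\mathscr G(\theta_0)$ and $\Xi=\sqrt N\langle\theta-\theta_0,\psi\rangle-\mathbb W_N$. Define
$$\begin{aligned}T_1&=\sum_i\langle Y_i-\mathscr G(\theta)(X_i),(w_\theta-w)(X_i)\rangle,& T_3&=N\langle R(\theta-\theta_0),w\rangle_{L^2_\lambda},\\ T_2&=\sum_i\langle\Delta_\theta(X_i),w(X_i)\rangle-N\langle\Delta_\theta,w\rangle_{L^2_\lambda},& T_4&=\langle\theta,\tilde\psi\rangle_{\mathcal H_N}.\end{aligned}$$
Here $\mathcal H_N$ is the RKHS of $\Pi_N$, and $T_4$ is the measurable linear functional associated with $\tilde\psi$. Let $\partial$ denote differentiation in the direction $\tilde\psi$. By (2),
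$$T_4-\partial\ell_N=\sqrt N\,\Xi+T,\qquad T=-T_1+T_2+T_3+T_4.\tag{5}$$
We claim that
$$E^\Pi[\,|T|\mid D_N]=O_P(\sqrt Nr_N).\tag{6}$$

Under the prior, $T_4$ is centred normal with variance $O(N\delta_N^2)$, so Lemma 4.2 applies to it.

Next let $\theta\in\Theta_N(m)$ and $\kappa=\delta_N/a_N\le1$. Under $P_\theta^N$, the variable $T_1$ is centred normal given the design, and $w_\theta-w$ is uniformly bounded. Thus
$$E_\theta^Ne^{\pm\kappa T_1}\le(1+C\kappa^2a_N^2)^N\le e^{CN\delta_N^2}.$$
The summands of $T_2$ are centred and bounded with variance $O(\delta_N^2)$, so also $E_\theta^Ne^{\pm T_2}\le e^{CN\delta_N^2}$. Lemma 4.2 therefore applies to $\kappa T_11_{\Theta_N(m)}$ and $T_21_{\Theta_N(m)}$. On $\Theta_N(m)$ we have $|T_3|\lesssim Nb_N$.

For arbitrary $\theta$,
$$|T_1|+|T_2|+|T_3|\lesssim N+\sum_i|Y_i|+N\|\theta\|_\infty.$$
By Fernique's theorem, Lemma 4.2 applies to $cN\delta_N^2\|\theta\|_\infty^2$ for small $c$, so $E^\Pi[\|\theta\|_\infty^2\mid D_N]=O_P(1)$. By Cauchy–Schwarz and Lemma 4.1, the contribution of $\Theta_N(m)^c$ to these three terms is $O_P(Ne^{-N\delta_N^2/2})$. This proves (6).

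### 4.3. Gaussian integration by parts

Let $\varphi\in C^1(\mathbb R)$ be bounded with bounded derivative. For fixed data, both $F=\varphi(\Xi)e^{\ell_N}$ and $\partial F$ are bounded on $\Theta$. Differentiating the Cameron–Martin formula gives $\int\partial F\,d\Pi_N=\int FT_4\,d\Pi_N$. Since $\partial\Xi=\sqrt Nv_\psi$, equation (5) yields
$$E^\Pi[v_\psi\varphi'(\Xi)-\Xi\varphi(\Xi)\mid D_N]=N^{-1/2}E^\Pi[T\varphi(\Xi)\mid D_N].\tag{7}$$

For continuous $k:\mathbb R\to[0,1]$, Stein's equation $v_\psi\varphi'(x)-x\varphi(x)=k(x)-\int k\,dN(0,v_\psi)$ has such a solution $\varphi$, with $\|\varphi\|_\infty\le\sqrt{\pi/(2v_\psi)}$ [CGS, Lemma 2.4]. Taking the supremum over $k$ and using (6), we get
$$\|\mathcal L(\Xi|D_N)-N(0,v_\psi)\|_{TV}=O_P(r_N).$$
The choice $\varphi=1$ in (7) gives $E^\Pi[\Xi|D_N]=O_P(r_N)$, which is the second line of (3). Translating $N(0,v_\psi)$ by $x$ changes it by $O(|x|)$ in total variation, so the first line follows. ∎

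## 5. Proofs for non-Abelian X-ray and Schrödinger equation

### 5.1. Proof of Theorem 2.1

We use the results of Section 6, where $\|h\|_-$ denotes the $H^{-1/2}$ norm of $h$ extended by zero. Condition 3.1 follows from (4). Theorem 6.1 and (9) give the unique smooth solution $\tilde\psi$ of (2).

We first show that $\sup_{\theta\in\Theta_N(m)}\|\theta-\theta_0\|_\infty\to0$. The embedding $H^\alpha\subset C(M)$ is compact. So any sequence $\theta^{(j)}\in\Theta_{N_j}(m)$ with $N_j\to\infty$ has a subsequence converging uniformly to some $\theta\in H^\alpha$, and $C_\theta=C_{\theta_0}$. The field $\theta$ is Hölder continuous, hence smooth by Proposition 6.3. By identifiability it equals $\theta_0$.

Now put $h=\theta-\theta_0$ with $\theta\in\Theta_N(m)$ and $N$ large. Lemma 6.4(a) and Proposition 6.2(a) give
$$\|h\|_-\lesssim\|\mathbb I_{\theta_0}h\|_{L^2_\lambda}\le m\delta_N+C\|h\|_\infty\|h\|_-.$$
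The last term can be absorbed, so $\|h\|_-\lesssim\delta_N$. By Proposition 6.2(b) and (c), Condition 3.2 holds with $a_N=\delta_N$ and $b_N=\delta_N^2$. Apply Theorem 3.3. ∎

### 5.2. Proof of Theorem 2.2

Write $f=\phi\circ\theta$, $f_0=\phi\circ\theta_0$ and $h=\theta-\theta_0$. Let $\mathbb V_f$ be the Dirichlet inverse of $\frac12\Delta-f$. It is self-adjoint, and bounded on $L^2$ and $L^\infty$ uniformly in $f\ge0$. The $u_f$ are uniformly bounded, $\inf u_{f_0}>0$, and (2) has a smooth solution. For these facts see [MNP21b, Section 5.1].

The identities
$$u_f-u_{f'}=\mathbb V_{f'}[(f-f')u_f],\qquad\mathbb V_f-\mathbb V_{f'}=\mathbb V_f(f-f')\mathbb V_{f'}$$
give Condition 3.1 with $\mathbb I_\theta=\mathbb V_f[u_f\phi'(\theta)\,\cdot\,]$. They also give $\|(\mathbb I_\theta-\mathbb I_{\theta_0})\tilde\psi\|_{L^2}\lesssim\|h\|_{L^2}$ and
$$R(h)=\mathbb V_{f_0}\big[(f-f_0)(u_f-u_{f_0})+(f-f_0-\phi'(\theta_0)h)u_{f_0}\big].$$
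The bracket has $L^1$ norm $O(\|h\|_{L^2}^2)$, and $\mathbb V_{f_0}\mathbb I_{\theta_0}\tilde\psi$ is bounded. Hence $|\langle R(h),\mathbb I_{\theta_0}\tilde\psi\rangle|\lesssim\|h\|_{L^2}^2$.

Let $\theta=\theta_1+\theta_2\in\Theta_N(m)$, $f_1=\phi\circ\theta_1$ and $z=u_{f_1}-u_{f_0}$. Then $\|z\|_{L^2}\lesssim\delta_N$. Since $f_1$ is bounded in $H^\alpha$ and $\alpha>d/2$, elliptic regularity gives $\|z\|_{H^{\alpha+2}}\lesssim1$. By interpolation, $\|z\|_{H^2}\lesssim a_N:=\delta_N^{\alpha/(\alpha+2)}$.

Finally $(f_1-f_0)u_{f_0}=\frac12\Delta z-f_1z$, and $\theta_1$ is uniformly bounded, so $\|h\|_{L^2}\lesssim a_N$. Theorem 3.3 applies with $b_N=a_N^2$. ∎

## 6. Analytical results for non-Abelian X-ray transforms

### 6.1. Main results

Let $M$ be simple, with unit sphere bundle $SM$, and let $W\in C^\infty(SM,GL(p,\mathbb R))$. For $f:M\to\mathbb R^p$ define
$$If(\gamma)=\int_0^\tau W(\dot\gamma(t))f(\gamma(t))\,dt,\qquad\mathcal Nf(x)=\int_{S_x}W(x,v)^*\,\frac{If}{\tau}(\gamma_{x,v})\,dv,$$
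where $\gamma_{x,v}$ is the maximal geodesic through $(x,v)$. By Santaló's formula, $\mathcal N$ is the bounded non-negative operator on $L^2(M)$ with quadratic form
$$Q(f)=\int|If|^2\,\tau^{-1}d\gamma.\tag{8}$$

**Theorem 6.1.** *The operator $\mathcal N$ is an isomorphism of $C^\infty(M,\mathbb R^p)$ if and only if $I$ is injective on $C^\infty(M,\mathbb R^p)$.*

The unweighted transform $I_0$ is injective on every simple manifold. The conjecture in [MM] concerns the operators $I_0^\sharp\mathbf t^{-2\kappa-1}I_0\rho^\kappa$, $\kappa>-1$. Here $I_0^\sharp$ is backprojection, $\rho$ is a boundary defining function, and $\mathbf t/\tau$ is a positive first integral of the geodesic flow, smooth on $SM$. Taking $W=(\tau/\mathbf t)^{1/2}$ proves the case $\kappa=0$ for every such $\mathbf t$. We do not treat the other exponents.

Embed $M$ in the interior of a simple manifold $M_1$, which we identify with a ball in $\mathbb R^d$. Shrinking $M_1$ if necessary, extend $W$ to an invertible weight on $SM_1$. Functions $f$ on $M$ are extended by zero, and $\|f\|_-=\|f\|_{H^{-1/2}(\mathbb R^d)}$. The measure $d\gamma$ extends to the manifold $\Gamma$ of maximal geodesics of $M_1^{int}$. Each such geodesic meets $M$ in at most one segment, whose length is $\tau$.

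To apply the theorem, extend $\theta_0$ to a smooth field with compact support in $M_1^{int}$. Let $S$ be a smooth $SO(n)$-valued function on $SM_1^{int}$ with $S'+\theta_0S=0$ along geodesics. Then $U_{\theta_0}(t)=S(t)S(\tau)^{-1}$. With the weight $Wh=S^{-1}hS$ on $\mathfrak{so}(n)$, formula (4) gives
$$\mathbb I_{\theta_0}h=S(0)(Ih)S(\tau)^{-1},\qquad\mathbb I_{\theta_0}^*\mathbb I_{\theta_0}=c_M\mathcal N.\tag{9}$$

**Proposition 6.2.** *Fix $\theta_0,\phi\in C^\infty(M,\mathfrak{so}(n))$. For $h\in\Theta$ with $\|h\|_\infty\le1$:*

*(a) $\|R(h)\|_{L^2_\lambda}\lesssim\|h\|_\infty\|h\|_-$;*

*(b) $\|(\mathbb I_{\theta_0+h}-\mathbb I_{\theta_0})\phi\|_{L^2_\lambda}\lesssim\|h\|_-$;*

*(c) $|\langle R(h),\mathbb I_{\theta_0}\phi\rangle_{L^2_\lambda}|\lesssim\|h\|_-^2$.*

When $\mathbb I_{\theta_0}$ is injective, (a) yields the tangential cone condition of [HNS].

**Proposition 6.3.** *Let $\theta_0\in C^\infty(M,\mathfrak{so}(n))$ and $\theta\in C^\beta(M,\mathfrak{so}(n))$ for some $0<\beta<1$. If $C_\theta=C_{\theta_0}$, then $\theta$ is smooth.*

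### 6.2. Estimates in $H^{-1/2}$

For $j=1,2$, consider operators
$$Pf(x)=\int_{S_x}\int_0^\infty t^{j-1}b(x,v,t)f(\exp_xtv)\,dt\,dv,\tag{10}$$
cut off on both sides to a compact subset of $M_1^{int}$. Suppose that all derivatives $(t\partial_t)^k\partial_{x,v}^\beta b$ are bounded. By simplicity of $M_1$, the kernel of $P$ satisfies
$$|\partial_x^\beta\partial_z^{\beta'}\mathcal K(x,x+z)|\lesssim|z|^{j-d-|\beta'|}.$$
A dyadic decomposition in $z$ shows that its Fourier transform in $z$ is a symbol in $S^{-j}_{1,0}$. So $P:H^{-1/2}\to H^{j-1/2}$ is bounded, with norm at most a multiple of the sum of finitely many of the bounds on $b$.

Along a geodesic $\gamma:[0,\tau]\to M$, put $f^\flat(t)=\int_t^\tau f(\gamma(s))\,ds$.

**Lemma 6.4.** *Let $f\in L^2(M)$.*

*(a) If $I$ is injective on $C^\infty(M)$, then $\|f\|_-^2\lesssim\int|If|^2d\gamma\lesssim Q(f)$.*

*(b) Uniformly in $r>0$,*
$$\int_{\{0<\tau\le r\}}\Big(|f^\flat(0)|^2+\frac1r\int_0^\tau|f^\flat|^2dt\Big)d\gamma\lesssim\|f\|_-^2.$$

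Part (a) is the classical argument of [SU]. Part (b) is a dual form of the velocity averaging lemma [GLPS].

*Proof.* (a) Let $I^\sharp$ be the adjoint of $I$ on $M_1$ with respect to $d\gamma$. The operator $I^\sharp I$ has the form (10) with $j=1$. Hence $I:H^{-1/2}_{comp}\to L^2$ and $I^\sharp:L^2\to H^{1/2}_{loc}$ are continuous. The principal symbol of $I^\sharp I$ is a positive multiple of $\int_{v\perp\xi}W^*W\,dv$ [DPSU, Lemma B.1], so it is elliptic.

A parametrix gives $\|f\|_-\lesssim\|If\|_{L^2(d\gamma)}+\|f\|_{H^{-1}}$ for all $f\in H^{-1/2}$ supported in $M$. Any such $f$ with $If=0$ is smooth, hence zero. The usual compactness argument then removes the last term.

(b) The bound for $f^\flat(0)=I_0f$ was just proved. From now on, fix $\chi\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$. Let $F=f\circ\gamma$, extended by zero to $\mathbb R$. If $0\le t\le\tau\le r$, then $f^\flat(t)=\int_0^\infty\chi(s/r)F(t+s)\,ds$. Moreover
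$$\int_{\mathbb R}\Big|\int_0^\infty\chi(s/r)F(t+s)\,ds\Big|^2dt=2r\int_{\mathbb R}\int_0^\infty k(s/r)\langle F(t+s),F(t)\rangle\,ds\,dt,$$
where $k(s)=\int_0^\infty\chi(u)\chi(u+s)\,du$. By Santaló's formula, the integral of this expression over $\Gamma$ is $2r\langle Pf,f\rangle$, where $P$ is given by (10) with $j=1$ and $b=k(t/r)$. These amplitudes satisfy the required bounds uniformly in $r$. ∎

### 6.3. The non-linear remainder. Proof of Proposition 6.2

Along $\gamma$, put $\tilde h=S^{-1}hS$, $A(t)=\int_t^\tau\tilde h$ and $V(t)=S(t)^{-1}U_{\theta_0+h}(t)S(\tau)$. Then $V$ is orthogonal, $V'=-\tilde hV$ and $V(\tau)=\mathrm{Id}$. Integration by parts gives
$$A=Wh^\flat+\int_t^\tau W'h^\flat,\qquad V-\mathrm{Id}=AV-\int_t^\tau A\tilde hV.$$
Lemma 6.4(b) with $r=\max\tau$ therefore yields
$$\int\Big(|A(0)|^2+|V(0)-\mathrm{Id}|^2+\int_0^\tau\big(|A|^2+|V-\mathrm{Id}|^2\big)dt\Big)d\gamma\lesssim\|h\|_-^2.\tag{11}$$

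We suppress the isometry $B\mapsto S(0)BS(\tau)^{-1}$ from (9). Then
$$R(h)=\int_0^\tau\tilde h(V-\mathrm{Id})\,dt,\qquad\mathbb I_{\theta_0+h}\phi=V(0)\int_0^\tau V^{-1}(W\phi)V\,dt.$$
By Cauchy–Schwarz,
$$\begin{aligned}\tau^{-1}|R(h)|^2&\le\|h\|_\infty^2\int_0^\tau|V-\mathrm{Id}|^2,\\ \tau^{-1}|(\mathbb I_{\theta_0+h}-\mathbb I_{\theta_0})\phi|^2&\lesssim|V(0)-\mathrm{Id}|^2+\int_0^\tau|V-\mathrm{Id}|^2.\end{aligned}$$
With (11), this proves (a) and (b).

For (c), insert $V-\mathrm{Id}=A+\int_t^\tau\tilde h(V-\mathrm{Id})$ to get
$$R(h)=\int_0^\tau\tilde hA\,dt+\int_0^\tau(A(0)-A)\,\tilde h\,(V-\mathrm{Id})\,dt.$$
We must pair this in $L^2(d\gamma)$ with $\tau^{-1}I\phi$. That function is smooth on $SM$ by [MNP21b, Proposition 6.13], or by (12) below. Extend it smoothly to $SM_1$. By Santaló's formula, the first term contributes $\langle Ph,h\rangle$ for a fixed operator (10) with $j=1$, which is $O(\|h\|_-^2)$. The second term contributes $O(\|h\|_-^2)$ by (11). ∎

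### 6.4. Regularity from scattering data. Proof of Proposition 6.3

On short geodesics $C_\theta=\mathrm{Id}+\tau\theta(\gamma(0))+o(\tau)$, so $\theta=\theta_0$ on $\partial M$. Extend $\theta$ by $\theta_0$ outside $M$. The extension is $C^\beta$, has compact support in $M_1^{int}$, and has the same scattering data on $M_1$ as $\theta_0$. For the rest of this proof, all transforms are taken on $M_1$.

Let $\zeta\in C_c^\infty(M_1^{int})$ equal one on $\operatorname{supp}\theta$. For $r\ge1$ put
$$\theta_r=\zeta\,\chi(|D|/r)\theta,\qquad h_r=\theta-\theta_r,\qquad e(r)=\|h_r\|_-.$$
Then $\|h_r\|_\infty\lesssim r^{-\beta}$ and $\|\theta_r\|_{C^k}\lesssim_kr^k$. Differentiating the ODE shows that $U_{\theta_r}$ and $C_{\theta_r}$ have $C^k$ norms $O(r^k)$ on compact sets.

For uniformly bounded fields $\vartheta,\vartheta'$, the weights in (4) differ by $O(\|\vartheta-\vartheta'\|_\infty)$ in $C^1[0,\tau]$. Integration by parts and Lemma 6.4(b) give
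$$\|\mathbb I_\vartheta h\|_{L^2(d\gamma)}\lesssim\|h\|_-,\qquad\|(\mathbb I_\vartheta-\mathbb I_{\vartheta'})h\|_{L^2(d\gamma)}\lesssim\|\vartheta-\vartheta'\|_\infty\|h\|_-.$$
Hence, for $1\le q\le r$,
$$C_{\theta_0}-C_{\theta_r}=\int_0^1\mathbb I_{\theta_r+sh_r}h_r\,ds=\mathbb I_{\theta_q}h_r+O_{L^2}(q^{-\beta}e(r)).$$

Apply the adjoint $\mathbb I_{\theta_q}^\sharp$, which maps $L^2(d\gamma)$ to $H^{1/2}_{loc}$ uniformly in $q$. The left side becomes a function with local $C^k$ norms $O(r^k)$. Since $U_{\theta_q}$ is orthogonal, the amplitude of $\mathbb I_{\theta_q}^\sharp\mathbb I_{\theta_q}-I_0^\sharp I_0$ vanishes at $t=0$. This difference thus has the form (10) with $j=2$, and its $H^{-1/2}\to H^{3/2}$ norm is $O(q^{k_0})$ for a fixed $k_0\ge1$.

Applying a parametrix of $I_0^\sharp I_0$, we obtain $h_r=F_1+F_2+F_3$ with
$$\|F_1\|_{H^k}\lesssim_kr^{k+1},\qquad\|F_2\|_{H^{1/2}}\lesssim q^{k_0}e(r),\qquad\|F_3\|_-\lesssim q^{-\beta}e(r).$$
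Take $q=r^{1/(2k_0)}$ and $\kappa=\beta/(2k_0)$. For fixed $\epsilon>0$, apply $\zeta(1-\chi(|D|/r^{1+\epsilon}))$ to $\theta=\theta_r+F_1+F_2+F_3$. This gives
$$e(r^{1+\epsilon})\lesssim r^{-\kappa}e(r)+r^{-l}\qquad\text{for every }l.$$
If $e(r)=O(r^{-s})$, a small enough $\epsilon$ now gives $e(r)=O(r^{-s-\kappa/2})$. Starting from $s=0$, we find that $e$ decays faster than any power. Interpolating with the bounds on $\|\theta_r\|_{C^k}$ shows that $(\theta_{2^j})_j$ converges in every $H^k$. So $\theta$ is smooth. ∎

### 6.5. Isomorphism property. Proof of Theorem 6.1

By (8), $I$ and $\mathcal N$ have the same kernel. Assume from now on that $I$ is injective on smooth functions.

#### 6.5.1. Short geodesics

Let $\rho$ be the signed distance to $\partial M$, positive in $M$, and use collar coordinates $(\rho,y)$ with $y\in\partial M$. For small $|a|$ and $\omega\in S_y\partial M$, let $\gamma_{a,\omega}$ be the geodesic tangent to $\{\rho=a\}$ at $(a,y)$ in the direction $\omega$.

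By strict convexity, $\rho\circ\gamma_{a,\omega}$ has a non-degenerate maximum at that point. The Morse lemma gives a smooth parameter $u$ such that
$$\gamma_{a,\omega}(u)=(a-u^2,\,y(a,\omega,u)).$$
Then $(a,\omega)$ are coordinates on $\Gamma$ near the geodesics tangent to $\partial M$. The segment in $M$ is $|u|\le\sqrt a$. By Whitney's theorem on even functions, $\tau/\sqrt a$ is smooth and positive in $(a,\omega)$.

Fix $a_0>0$ so small that this description holds for $|a|\le2a_0$, and that $\omega\mapsto y(a,\omega,u)$ is a submersion for $u^2\le a\le2a_0$.

We regard $f(\rho)$ as a function on $\partial M$ and $If(a)$ as a function on $S\partial M$, and write $|\cdot|_\sigma$ for the $H^\sigma$ norm on either manifold. Call a family of operators *smooth* if, for each $k$, there is an $l$ such that it is $C^k$ in its parameters as a map $H^{\sigma+l}\to H^\sigma$, for all real $\sigma$. Define the Abel transform
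$$g(a)=Jf(a)=\int_0^a(a-\rho)^{-1/2}f(\rho)\,d\rho.$$
On distributions supported in $[0,\infty)$, its inverse is $J^{-1}=\pi^{-1}\partial_aJ$, with Fourier multiplier $(i\xi/\pi)^{1/2}$.

**Lemma 6.5.** *There are smooth families $K(a,\rho)$ and $L(a,\rho)$, $0\le\rho\le a\le a_0$, such that for $f\in L^2(M)$*
$$If(a)=\int_0^a(a-\rho)^{-1/2}K(a,\rho)f(\rho)\,d\rho=K(a,a)g(a)+\int_0^aL(a,s)g(s)\,ds.\tag{12}$$
*The family $L$ is uniformly bounded from $H^{1/2}$ to $H^{-3/2}$. The operator $K(a,a)$ is pull-back by $S\partial M\to\partial M$ followed by multiplication by a smooth invertible matrix.*

*Proof.* Put $k(a,u)\phi=W\,\frac{dt}{du}\,\phi(y(a,\cdot,u))$, so that $If(a)=\int_{|u|\le\sqrt a}k(a,u)f(a-u^2)\,du$. Pull-back by a submersion of closed manifolds is bounded on every $H^\sigma$. So the derivatives of $k$ of order $j$ map $H^\sigma$ to $H^{\sigma-j}$.

Define $K(a,a-u^2)=\frac12(k(a,u)+k(a,-u))$. This gives the first identity, and $K$ is smooth by evenness. The derivative $\partial_\rho K=-\frac14\int_{-1}^1\partial_u^2k(a,tu)\,dt$ loses two derivatives.

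By Abel inversion, the family
$$L(a,s)=-\frac1\pi\int_0^1t^{-1/2}(1-t)^{1/2}(\partial_\rho K)(a,s+t(a-s))\,dt$$
solves $\int_\rho^aL(a,s)(s-\rho)^{-1/2}ds=(a-\rho)^{-1/2}(K(a,\rho)-K(a,a))$. Fubini's theorem gives the second identity. ∎

For smooth $f$, the substitution $\rho=at$ in (12) shows that $\tau^{-1}If$ is smooth in $(a,\omega)$, and hence on $SM$. Thus $\mathcal N$ maps $C^\infty(M)$ into itself. By the closed graph and open mapping theorems, it remains to prove surjectivity.

#### 6.5.2. Commutators

Define
$$[f]_\gamma^2=|f^\flat(0)|^2+\frac1\tau\int_0^\tau|f^\flat|^2dt,\qquad\|f\|_*^2=\int[f]_\gamma^2\,\tau^{-1}d\gamma.$$
Cauchy–Schwarz and Santaló's formula give $\|f\|_*\lesssim\|f\|_{L^2}$.

Let $\mathcal V$ be the space of operators $Z=Z_0+\frac12\operatorname{div}Z_0$, where $Z_0$ is a smooth vector field on $M$ tangent to $\partial M$. Each generates a group $e^{\epsilon Z}$ of isometries of $L^2(M)$, and commutes with extension by zero. Let $\mathcal A\supset C^\infty(M)$ be the common domain in $L^2(M)$ of all products of these generators.

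**Lemma 6.6.** *(a) Every iterated commutator $\mathcal N'$ of $\mathcal N$ with elements of $\mathcal V$ satisfies $|\langle\mathcal N'f,f'\rangle|\lesssim\|f\|_*\|f'\|_*$.*

*(b) The operators $\mathcal N$ and $(\mathcal N+\delta)^{-1}$, $\delta>0$, preserve $\mathcal A$.*

*Proof.* Let $\mathcal P$ be the manifold of geodesics in $\Gamma$ with two marked points $\gamma(t),\gamma(t')$, and $\mathcal P_M$ the subset where both lie in $M$. Near $\Sigma=\mathcal P_M\cap\{\tau=0\}$ we have coordinates $(a,\omega,u,u')$, in which $\Sigma=\{a=u=u'=0\}$. On $\mathcal P_M$, substitute
$$a=z^2,\qquad u=zs,\qquad u'=zs',\qquad s,s'\in[-1,1].$$
Let $\mathcal S$ be the class of smooth matrix functions $B$ on $\mathcal P_M\setminus\Sigma$ such that $\tau B$ is smooth in $(z,\omega,s,s')$ up to $z=0$. For $B\in\mathcal S$, define $\mathcal N_B$ by
$$\langle\mathcal N_Bf,f'\rangle=\int_{\mathcal P_M}\langle Bf(\gamma(t)),f'(\gamma(t'))\rangle\,dt\,dt'\,d\gamma.$$
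The operator $\mathcal N$ corresponds to $B=\tau^{-1}W(\dot\gamma(t'))^*W(\dot\gamma(t))$. We have $|\partial_t^i\partial_{t'}^jB|\lesssim\tau^{-1-i-j}$. Integrating by parts once in $t$ and once in $t'$ gives
$$|\langle\mathcal N_Bf,f'\rangle|\lesssim\|\tau B\|_{C^2}\|f\|_*\|f'\|_*,\tag{13}$$
where near $\Sigma$ the $C^2$ norm is taken in the new variables.

Extend $Z_0$ with compact support in $M_1^{int}$, and let $\Phi_\epsilon$ be its flow. Moving both marked points by $\Phi_\epsilon$ defines a flow on $\mathcal P$. This flow is smooth even where the points coincide. Indeed, describe a marked geodesic by $(x,v,l)$, with marked points $x$ and $\exp_xlv$. Then
$$\exp_{\Phi_\epsilon(x)}^{-1}\Phi_\epsilon(\exp_xlv)=l\,\mathsf v$$
with $\mathsf v$ smooth and non-zero, and the flow is $(x,v,l)\mapsto(\Phi_\epsilon(x),\mathsf v/|\mathsf v|,l|\mathsf v|)$.

This flow preserves $\mathcal P_M$ and $\Sigma$. Its generator $\hat Z$ therefore satisfies $\hat Zu,\hat Zu'\in zC^\infty$ in the new variables. Since $a=\rho(x)+u^2$ and $Z_0\rho\in\rho\,C^\infty$, we also have $\hat Za\in z^2C^\infty$. It follows that $\hat Zz/z$, $\hat Zs$, $\hat Zs'$ and $\hat Z\tau/\tau$ are smooth in the new variables.

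A change of variables now gives $e^{-\epsilon Z}\mathcal N_Be^{\epsilon Z}=\mathcal N_{B_\epsilon}$, where $\tau B_\epsilon$ is jointly smooth in $\epsilon$ and the new variables. By (13), this family is differentiable in the operator norm of $L^2$, with derivative $\mathcal N_{B'}$ at zero for some $B'\in\mathcal S$. Hence $\mathcal N_B$ preserves the domain of $Z$, and $[\mathcal N_B,Z]=\mathcal N_{B'}$. Iterating proves (a).

Norm differentiability passes to inverses and products. So each element of the algebra generated by the $\mathcal N_B$ and $(\mathcal N+\delta)^{-1}$ preserves the domain of every $Z$, and its commutator with $Z$ lies in the same algebra. Induction proves (b). ∎

#### 6.5.3. A compactness estimate

Fix finitely many $Z_j\in\mathcal V$ whose vector fields generate, over $C^\infty(M)$, all vector fields tangent to $\partial M$.

**Lemma 6.7.** *For every $\epsilon>0$ there is a $C_\epsilon$ such that*
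$$\|f\|_*^2\le\epsilon\sum_j\|Z_jf\|_-^2+C_\epsilon Q(f),\qquad f\in\mathcal A.$$

*Proof.* Let $g=Jf$ and $\eta=R^{-2}\le a_0$, with $R\geq1$. We prove three inequalities whose implicit constants do not depend on $R$:
$$\|f\|_*^2\lesssim\int_0^\eta a^{-1/2}|g|_0^2\,da+C_R\|f\|_-^2,\tag{14}$$
$$\int_0^\eta a^{-1/2}|g|_0^2\,da\lesssim Q(f)+\int_0^\eta|g|_{1/2}^2\,da,\tag{15}$$
$$\int_0^\eta|g|_{1/2}^2\,da\lesssim R^{-1}\sum_j\|Z_jf\|_-^2+R\|f\|_-^2.\tag{16}$$
Together with Lemma 6.4(a), they give the result for large $R$.

*Proof of (14).* For $r\le\eta/2$, put $f_r=\chi(\rho/a_0)J^{-1}[\chi(\cdot/r)g]$. Since $g$ is locally $H^{1/2}$ in $a$, we have $f_r\in L^2(M)$. Also $f_r=f$ on $\{\rho<r\}$, and the multiplier of $J^{-1}$ gives $\|f_r\|_-^2\lesssim\int_0^{2r}|g|_0^2$.

Geodesics with $r/2<a\le r$ have $\tau\simeq\sqrt r$ and stay in $\{\rho\le r\}$. Lemma 6.4(b), applied to $f_r$, gives
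$$\int_{\{r/2<a\le r\}}[f]_\gamma^2\,\tau^{-1}d\gamma\lesssim r^{-1/2}\int_0^{2r}|g|_0^2\,da.$$
Sum over $r=2^{-k}\eta$, $k\ge1$. The remaining geodesics have length bounded below in terms of $R$, so Lemma 6.4(b) bounds their contribution by $C_R\|f\|_-^2$.

*Proof of (15).* The operator $K(a,a)$ has a left inverse $K^\dagger$ bounded on every $H^\sigma$: multiply by the inverse matrix and average over fibres. By (12),
$$g=K^\dagger If+e,\qquad|e(a)|_{-3/2}\lesssim\int_0^a|g|_{1/2}.$$
Let $\Lambda=(1-\Delta_{\partial M})^{1/2}$. Use this identity on the spectral subspace $\Lambda\le a^{-1/2}$, and the norm $|g(a)|_{1/2}$ on its complement. We obtain
$$a^{-1/4}|g(a)|_0\lesssim a^{-1/4}|If(a)|_0+\frac1a\int_0^a|g|_{1/2}+|g(a)|_{1/2}.$$
Since $\int_0^{a_0}a^{-1/2}|If|_0^2\,da\lesssim Q(f)$, Hardy's inequality gives (15).

*Proof of (16).* Let $F=e^{-\rho}\chi(\rho/a_0)f$ on $\mathbb R\times\partial M$. On $[0,a_0]$,
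$$e^{-a}g=\sqrt\pi\,(1+\partial_a)^{-1/2}F.\tag{17}$$
Expand in eigenfunctions of $\Lambda$, with eigenvalues $\nu\ge1$, and take the Fourier transform in the first variable. By Cauchy–Schwarz, the part of a component of (17) with $|\xi|\le R$ has squared supremum norm $\lesssim R\int_{|\xi|\le R}|\hat F_\nu|^2$. Integrate this over an interval of length $\eta=R^{-2}$, and use Plancherel's theorem for $|\xi|>R$. This gives
$$\int_0^\eta|g|_{1/2}^2\,da\lesssim\sum_\nu\int\frac{\nu}{R+|\xi|}|\hat F_\nu|^2d\xi\le\sum_\nu\int\frac{2\nu^2/R+R}{\nu+|\xi|}|\hat F_\nu|^2d\xi.$$
The right side is comparable to $R^{-1}\|\Lambda F\|_{H^{-1/2}}^2+R\|F\|_{H^{-1/2}}^2$.

Write $\Lambda=A_0+\sum_iA_iV_i$, with vector fields $V_i$ on $\partial M$ and pseudodifferential operators $A_i$ of order zero on $\partial M$. The $A_i$ and their adjoints are bounded on $L^2(\mathbb R\times\partial M)$ and $H^1(\mathbb R\times\partial M)$, hence on $H^{-1/2}$. So $\|\Lambda F\|_{H^{-1/2}}\lesssim\|f\|_-+\sum_j\|Z_jf\|_-$, which proves (16). ∎

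#### 6.5.4. Conormal regularity

Given $\psi\in C^\infty(M)$, put $f=f_\delta=(\mathcal N+\delta)^{-1}\psi\in\mathcal A$. Let $E_k$ be the sum of $\|Z_{j_1}\cdots Z_{j_l}f\|_-^2$ over all words of length $l\le k$. We prove by induction on $k$ that, uniformly in $\delta$,
$$E_k=O(1)\quad\text{and}\quad Q(Z^kf)=O(1)\ \text{ for each }Z\in\mathcal V.\tag{18}$$
For $k=0$ this follows from $\|f\|_-^2\lesssim Q(f)\le\langle\psi,f\rangle\lesssim\|f\|_-$.

Let $k\ge1$ and fix $Z$. Define symmetric forms on $\mathcal A$ by
$$q_0(f,f')=\langle(\mathcal N+\delta)f,f'\rangle,\qquad q_{j+1}(f,f')=q_j(Zf,f')+q_j(f,Zf').$$
For $j\ge1$ these do not depend on $\delta$, and they are bounded for $\|\cdot\|_*$ by Lemma 6.6. Since $Z$ is skew-symmetric,
$$\langle Z^k\psi,Z^kf\rangle=(-1)^kq_0(f,Z^{2k}f)=\sum_{j=0}^k(-1)^j\binom kjq_j(Z^{k-j}f,Z^kf).$$
The term $j=0$ is at least $Q(Z^kf)$. The other terms can be written using at most $k-1$ derivatives in each argument:
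$$\begin{aligned}q_1(Z^{k-1}f,Z^kf)&=\tfrac12q_2(Z^{k-1}f,Z^{k-1}f),\\ q_j(Z^{k-j}f,Z^kf)&=q_{j+1}(Z^{k-j}f,Z^{k-1}f)-q_j(Z^{k-j+1}f,Z^{k-1}f),\qquad j\ge2.\end{aligned}$$
By Lemma 6.7 and the induction hypothesis, for every $\epsilon>0$,
$$Q(Z^kf)\le CE_k^{1/2}+C\sum_{i<k}\|Z^if\|_*^2\le\epsilon E_k+C_\epsilon.\tag{19}$$

By polarisation, each word of length $k$ is a linear combination of $k$-th powers of elements of $\mathcal V$, plus shorter words with smooth coefficients. Lemma 6.4(a) thus gives $E_k\lesssim E_{k-1}+\sum_ZQ(Z^kf)$, with a finite sum depending only on $k$. Taking $\epsilon$ small in (19) bounds $E_k$, and (19) then bounds $Q(Z^kf)$ for every $Z$. This proves (18).

Put $g_\delta=Jf_\delta$. By (17), (18) and the inequality $\nu+|\xi|\le\nu(1+|\xi|)$, the family $g_\delta$ is bounded in $L^2((0,a_0);H^\sigma)$ for every $\sigma$. By (15), $a^{-1/4}g_\delta$ is bounded in $L^2((0,a_0);L^2)$. By interpolation, $a^{-1/8}g_\delta$ is bounded in every $L^2((0,a_0);H^\sigma)$.

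Take weak limits along a sequence $\delta\to0$, in $H^{-1/2}$ and in these spaces. We obtain a distribution $f$ supported in $M$ such that all $Z_{j_1}\cdots Z_{j_l}f$ lie in $H^{-1/2}$. In particular $\mathrm{WF}(f)\subset N^*\partial M$. By Cauchy–Schwarz,
$$G:=a^{-1/2}Jf\in L^1((0,a_0);H^\sigma)\qquad\text{for every }\sigma.\tag{20}$$

#### 6.5.5. Boundary behaviour

Let $a_1=a_0/3$ and $\chi_1(a)=\chi(a/a_1)$, viewed as a function on $\Gamma$. Split the weight $\tau^{-1}$ in (8) into $\chi_1\tau^{-1}$ and $(1-\chi_1)\tau^{-1}$, and write $\mathcal N=\mathcal N_1+\mathcal N_2$ accordingly.

Extended by zero to geodesics that miss $M$, the second weight is smooth and compactly supported on geodesics transversal to $\partial M$. No covector in $\mathrm{WF}(f)$ annihilates the tangent of such a geodesic. So $If$ is smooth there, and $\mathcal N_2f$ is smooth on $M_1^{int}$.

Define
$$H(a)=K(a,a)G(a)+TG(a),\qquad TG(a)=a^{-1/2}\int_0^aL(a,s)s^{1/2}G(s)\,ds.\tag{21}$$
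By (12), $H$ is the weak limit of $a^{-1/2}If_\delta$. Taking adjoints in (12) shows that $\mathcal N_1f_\delta$ converges weakly to
$$\Psi(\rho)=\int_\rho^{a_0}(a-\rho)^{-1/2}K^\sharp(a,\rho)\chi_1(a)H(a)\,da.$$
Here $K^\sharp$ is the adjoint of $K$ for the smooth positive densities induced by the volume of $M$ and by $\sqrt a\,\tau^{-1}d\gamma$. It is again a smooth family.

Since $\delta f_\delta\to0$ in $H^{-1/2}$, we have $\Psi=\psi-\mathcal N_2f$ in the interior of $M$. So $\Psi$ is smooth up to $\rho=0$. It also vanishes near $\rho=a_0$. Consequently
$$\int_t^{a_0}(\rho-t)^{-1/2}\Psi(\rho)\,d\rho=\int_t^{a_0}\widetilde K(a,t)\chi_1(a)H(a)\,da$$
is smooth for $t\ge0$, where
$$\widetilde K(a,t)=\int_0^1(s(1-s))^{-1/2}K^\sharp(a,t+s(a-t))\,ds.$$
Differentiating in $t$, we find that
$$\pi K^\sharp(t,t)H(t)-\int_t^{a_0}\partial_t\widetilde K(a,t)\chi_1(a)H(a)\,da\quad\text{is smooth on }[0,a_1)\times\partial M.\tag{22}$$

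Let $\mathcal F^{-1}$ be the class of functions that are integrable on $(0,a_0)$ with values in every $H^\sigma$. For $k\ge0$, let $\mathcal F^k$ be the subclass of those that are $C^k$ on $[0,a_1)$ with values in every $H^\sigma$. By (20), $G\in\mathcal F^{-1}$.

Suppose $G\in\mathcal F^k$. We first check that $TG\in\mathcal F^{k+1}$. For $k=-1$ this follows from $s^{1/2}\le a^{1/2}$ and dominated convergence. For $k\ge0$ it follows from
$$(TG)'(a)=L(a,a)G(a)+\int_0^1\big(a\,\partial_aL-\tfrac12L\big)(a,as)\,s^{1/2}G(as)\,ds.$$
Thus $H\in\mathcal F^k$ by (21), and the integral in (22) belongs to $\mathcal F^{k+1}$. Equations (21) and (22) then give $K^\sharp(a,a)K(a,a)G\in\mathcal F^{k+1}$. By Lemma 6.5, $K^\sharp(a,a)K(a,a)$ is multiplication by a smooth positive definite matrix. Hence $G\in\mathcal F^{k+1}$.

By induction, $G$ is smooth up to $a=0$. For $\rho<a_1$, with $\rho_+=\max(\rho,0)$,
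$$f=J^{-1}(a_+^{1/2}G)=\frac1\pi\,\partial_\rho\Big(\rho_+\int_0^1(1-s)^{-1/2}s^{1/2}G(\rho s)\,ds\Big).$$
This is the extension by zero of a function smooth up to $\rho=0$. We already know that $f$ is smooth in the interior, so $f\in C^\infty(M)$. Finally $\mathcal N_1f=\Psi$ by (12), and therefore $\mathcal Nf=\psi$. ∎
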